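\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\hypersetup{colorlinks=true, urlcolor=black, linkcolor=black, citecolor=black}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\CRP}{\mathrm{GapCRP}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\ts}{\textstyle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{examp}[theorem]{Example}

\begin{document}

\title[Joins and the covering radius of lattices]{Joins and the complexity of the covering radius of lattices}
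\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a binary linear code, $C\subseteq \FF_2^E$, a lattice, $\Lambda(C)$, lying between
$2\ZZ^{8|E|}$ and $\ZZ^{8|E|}$. We show that, for $2\leq p<\infty$, its covering radius in the $\ell_p$ norm satisfies
$$
\cov_p(\Lambda(C))^p = 2|E|+2\mu(C),
$$
where $\mu(C)$ is the largest cardinality of a join of $C$. From this we deduce that the Euclidean
covering radius problem for lattices is $\Pi_2$-complete, as conjectured by Micciancio, and that it remains
$\Pi_2$-hard when a constant approximation factor is allowed, which answers a question of Haviv and Regev.
We then prove that one constant $\gamma>1$ and one deterministic construction of full rank lattices give
$\Pi_2$-hardness of approximation in all $\ell_p$ norms, $1\leq p\leq\infty$, and, more generally, in every
efficiently computable family of symmetric norms.
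\end{abstract}
\maketitle

\section{Introduction}
The covering radius of a full rank lattice $\Lambda\subseteq \RR^N$, with respect to a norm, is
$$
\ts \cov(\Lambda)=\max_{x\in\RR^N}\min_{v\in\Lambda}\|x-v\|.
$$
It is one of the basic invariants of the geometry of numbers, and its computational complexity has been
much harder to determine than that of the shortest and closest vector problems. Because of the alternation of
quantifiers in its definition, the natural class for it is $\Pi_2$, in the second level of the polynomial
hierarchy. Micciancio \cite{Mi04} related the Euclidean problem to lattice cryptography and conjectured that it is $\Pi_2$-hard.
By \cite{GMR05}, it belongs to $\Pi_2$, and its approximation within a factor of $2$ belongs to $\mathsf{AM}$.
For linear codes the analogous problem is $\Pi_2$-complete \cite{Mc84}, and $\Pi_2$-hard to approximate within some
constant \cite{GMR05}. For lattices, Haviv and Regev \cite{HR12} proved $\Pi_2$-hardness of approximation in the
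$\ell_p$ norm for $p=\infty$ and for all sufficiently large $p$, and asked for an extension to $p=2$. Recently, Bennett and Ly \cite{BL26}
obtained $\mathsf{NP}$-hardness of approximation for all $p$ above an explicit value, close to $35.31$.
We know of no earlier proof of $\Pi_2$-hardness, or of hardness of approximation, in the Euclidean norm.
\smallskip

In this article we prove both, and we extend them to a large class of norms.

\begin{definition}\label{def: problem}
Let $\gamma\geq 1$. An instance of $\CRP_\gamma$ consists of a rational basis of a full rank lattice $\Lambda$ and a rational
number $r>0$. It is positive if $\cov(\Lambda)\leq r$ and negative if $\cov(\Lambda)>\gamma r$.
\end{definition}

\noindent
Our approach is to construct lattices whose covering radius is determined by the following
combinatorial invariant. We identify a word of $\FF_2^E$ with its support.

\begin{definition}\label{def: join}
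A \emph{join} of a linear code $C\subseteq \FF_2^E$ is a set $J\subseteq E$ with $|J\cap c|\leq |c|/2$, for all $c\in C$.
The largest cardinality of a join of $C$ is denoted by $\mu(C)$.
\end{definition}

\noindent
For the cycle space of a graph this is the maximum vertex join number of \cite{Fr93,SoZa93}; see \cite{BBN26} for joins of matroids.
We will define a lattice $\Lambda(C)$, with $2\ZZ^{8|E|}\subseteq \Lambda(C)\subseteq \ZZ^{8|E|}$, and show, in
Theorem~\ref{thm: formula}, that its covering radius in the $\ell_p$ norm is given by
$$
\cov_p(\Lambda(C))^p = 2|E|+2\mu(C), \quad\text{for } 2\leq p<\infty.
$$
It follows that, for some $\gamma>1$, the Euclidean $\CRP_\gamma$ is $\Pi_2$-hard, even for these lattices
(Theorem~\ref{thm: euclidean}), and hence that Micciancio's conjecture holds (Corollary~\ref{cor: complete}).
Moreover, by Theorem~\ref{thm: symmetric}, there is an absolute constant $\gamma>1$ such that $\CRP_\gamma$ is $\Pi_2$-hard in every
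efficiently computable family of norms that are invariant under permutations and sign changes of the coordinates.
This includes the whole range of $\ell_p$ norms, from $p=1$ to $p=\infty$.
\smallskip

Our interest in joins comes from the work of Neves, Vaz Pinto and Villarreal \cite{NVV}.
They associate to a graph, $G$, a binomial ideal, $I(X_G)$, which contains all differences of squares of variables.
Exponents then matter only modulo $2$, the binomials of the ideal are described by even subgraphs, and, for bipartite $G$,
the Castelnuovo--Mumford regularity turns out to be the maximum vertex join number. The differences of squares are analogous to our
sublattice $2\ZZ^N$, and the degree of a monomial to a distance. The difficulty for lattices is that a point far from the lattice
need not have integer coordinates, and so need not have a parity. We overcome it by replacing each coordinate of $C$ with a block of eight,
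in which the lattices $D_8\subseteq E_8$ have a common deep hole.
\smallskip

This article is organized as follows. In Section~\ref{sec: lattices} we study the block
(Propositions~\ref{prop: block upper} and \ref{prop: block lower}) and define $\Lambda(C)$.
In Section~\ref{sec: radius} we compute its covering radius (Theorem~\ref{thm: formula}) and, in the case of a graph, we express
it in terms of ear decompositions (Corollary~\ref{cor: graphs}). In Section~\ref{sec: hardness} we encode quantified formulas by joins
(Proposition~\ref{prop: code gap}) and prove the hardness results, first for the lattices $\Lambda(C)$
(Theorem~\ref{thm: euclidean}) and then for symmetric norms (Theorem~\ref{thm: symmetric}).

\section{The lattices}\label{sec: lattices}

\subsection{Assumptions and notation}
All codes are binary and linear, and all lattices have full rank, unless stated otherwise.
We write $\|\cdot\|_p$ for the $\ell_p$ norm, $\cov_p$ for the corresponding covering radius
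and $\one$ for a vector with all coordinates equal to $1$. When a word of $\FF_2^E$ is used as a real vector, its coordinates
are taken in $\set{0,1}$. Hardness is always meant with respect to deterministic, polynomial time, many-one reductions.

\subsection{Joins and cosets}
The next observation, which underlies \cite{SoZa93}, identifies $\mu(C)$ with the covering radius of $C$ in the Hamming metric.

\begin{prop}\label{prop: joins and cosets}
A set $J\subseteq E$ is a join of $C$ if and only if it has minimum cardinality in the coset $J+C$. In particular,
$$
\ts \mu(C)=\max_{y\in \FF_2^E}\,\min_{J\in y+C}|J|.
$$
\end{prop}

\begin{proof}
For every $c\in C$, we have $|J+c|=|J|+|c|-2|J\cap c|$.
\end{proof}

\subsection{The block}
Let $Q=\FF_2^3$ and let $H\subseteq \FF_2^Q$ be the extended Hamming code, i.e., the space of affine functions
$$
f(z)=a_0+a_1z_1+a_2z_2+a_3z_3 .
$$
Denote the coefficient $a_3$ by $\lambda(f)$. Let $L\subseteq \ZZ^Q$ be the lattice of vectors whose reduction modulo $2$ belongs to $H$.
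We regard $\lambda$ also as a homomorphism $L\to\FF_2$ and, for $b\in\FF_2$, we set $L_b=\lambda^{-1}(b)$.
Up to scaling, $L$ and $L_0$ are the root lattices $E_8$ and $D_8$. Their covering radii and deep holes are classical \cite{CS99},
but we give short proofs of what we need.

\begin{prop}\label{prop: cosets of H}
Each coset of $H$ contains either a word of cardinality at most $1$, or four pairwise disjoint words of cardinality $2$.
\end{prop}

\begin{proof}
Consider the surjective linear map $\FF_2^Q\to \FF_2\times Q$ sending $g$ to $(|g|,\sum_{z\in g}z)$.
The support of an affine function is empty, an affine plane or $Q$, and so $H$ lies in the kernel. As both spaces have dimension $4$,
they are equal. The coset with image $(0,0)$ contains the empty word, the coset with image $(1,t)$ contains $\set{t}$ and the coset
with image $(0,t)$, for $t\neq 0$, contains the four pairs $\set{z,z+t}$.
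\end{proof}

\begin{prop}\label{prop: block upper}
Let $x\in \RR^Q$.
\begin{enumerate}
\item[(i)] There exists $v\in L$ with $\|x-v\|_2^2\leq 2$ and $\|x-v\|_\infty\leq 1$.
\item[(ii)] For each $b\in\FF_2$, there exists $v\in L_b$ with $\|x-v\|_2^2\leq 4$ and $\|x-v\|_\infty\leq 1$.
\end{enumerate}
\end{prop}

\begin{proof}
The sets $L_0$ and $L_1$ are invariant under translations by $2\ZZ^Q$ and under sign changes of the coordinates. We may therefore assume
that $x\in[0,1]^Q$. We will take for $v$ a word $f\in H$, so that the condition on the $\ell_\infty$ norm is automatic.
Set $s=\one-2x\in[-1,1]^Q$ and $\sigma_f=\one-2f\in\set{-1,1}^Q$. Then $x-f=(\sigma_f-s)/2$ and
\begin{equation}\label{eq: distance}
\ts \|x-f\|_2^2=\frac14\left(8+\|s\|_2^2-2\langle s,\sigma_f\rangle\right).
\end{equation}

\noindent
(ii) The functions $f=bz_3$ and $f=bz_3+1$ both satisfy $\lambda(f)=b$, and their sign vectors are opposite. For one of them
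$\langle s,\sigma_f\rangle\geq 0$. Since $\|s\|_2^2\leq 8$, the right side of \eqref{eq: distance} is then at most $4$.
\smallskip

\noindent
(i) By \eqref{eq: distance}, it is enough to find $f\in H$ with $\langle s,\sigma_f\rangle\geq \|s\|_2^2/2$.
The sign vectors of the eight linear functions are orthogonal and have squared length $8$. Hence the squares of their inner products with $s$
add up to $8\|s\|_2^2$. Adding the constant $1$ to the function if necessary, we obtain $f\in H$ with $\langle s,\sigma_f\rangle\geq \|s\|_2$.
This suffices if $\|s\|_2\leq 2$.

Assume now that $\|s\|_2>2$, so that $\|s\|_1\geq \|s\|_2^2>4$. Let $g=\set{z\in Q : s_z<0}$. For every $f\in H$,
$$
\ts \langle s,\sigma_f\rangle=\|s\|_1-2\sum_{z\in f+g}|s_z|.
$$
Apply Proposition~\ref{prop: cosets of H} to $g+H$. In the first case we can choose $f$ so that the last sum is at most $1$, and
$1<\|s\|_1/4$. In the second case, for one of the four disjoint pairs, the sum is at most $\|s\|_1/4$. In either case,
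$\langle s,\sigma_f\rangle\geq \|s\|_1/2\geq \|s\|_2^2/2$.
\end{proof}

The two bounds are attained at the same point. For $a\in\FF_2$, let $h_a\in\set{0,1}^Q$ be the vector of values of the function $z_1z_2+az_3$.

\begin{prop}\label{prop: block lower}
Let $v\in L_b$. Then $h_a-v$ has at least two odd coordinates and, if $a\neq b$, it has four.
\end{prop}

\begin{proof}
Modulo $2$, the vector $h_a-v$ is a function of the form
$$
z_1z_2+a_0+a_1z_1+a_2z_2+(a+b)z_3 .
$$
If $a=b$, it is nonzero and does not depend on $z_3$, and thus it takes the value $1$ at least twice. If $a\neq b$, it takes the value $1$
exactly once for each choice of $(z_1,z_2)$.
\end{proof}

\subsection{The lattice of a code}
We write the elements of $(\RR^Q)^E$ as $x=(x_e)_{e\in E}$, with $x_e\in\RR^Q$. For $v\in L^E$, we set
$\lambda(v)=(\lambda(v_e))_{e\in E}\in\FF_2^E$.

\begin{definition}\label{def: lattice}
The lattice of a code $C\subseteq\FF_2^E$ is $\Lambda(C)=\set{v\in L^E : \lambda(v)\in C}$.
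\end{definition}

\noindent
Let $N=8|E|$. Then $2\ZZ^N\subseteq\Lambda(C)\subseteq\ZZ^N$, so that $\Lambda(C)$ arises from a binary code of length $N$ by
Construction~A \cite{CS99}. A basis of this longer code in reduced echelon form, together with twice the unit vectors of the
non-pivot positions, is a basis of $\Lambda(C)$. In particular, a basis can be computed from $C$ in polynomial time.

\begin{rmk}
Applying Construction~A directly to $C$ would not serve our purpose. The point $\frac12\one$ is at squared Euclidean distance $|E|/4$
from $C+2\ZZ^E$, for every $C$, and this hides $\mu(C)$ whenever $\mu(C)<|E|/4$. The codes of Section~\ref{sec: hardness} are in this range.
\end{rmk}

\section{Covering radius}\label{sec: radius}

\subsection{Covering radius and joins}
The next two results translate between points of $\RR^N$ and cosets of $C$. We state them block by block,
as this will be needed for symmetric norms.

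\begin{prop}\label{prop: rounding}
For every $x\in(\RR^Q)^E$ there exists $y\in\FF_2^E$ with the following property. For each $J\in y+C$ there exists $v\in\Lambda(C)$ such that
$\|x-v\|_\infty\leq 1$ and
$$
\|x_e-v_e\|_2^2\leq\begin{cases} 2, & \text{if } e\notin J,\\ 4, & \text{if } e\in J.\end{cases}
$$
\end{prop}

\begin{proof}
For each $e$, let $v'_e\in L$ be given by Proposition~\ref{prop: block upper}(i), applied to $x_e$, and set $y=\lambda(v')$.
Let $J\in y+C$. If $e\notin J$, take $v_e=v'_e$. If $e\in J$, let $v_e\in L_{y_e+1}$ be given by Proposition~\ref{prop: block upper}(ii).
Then $\lambda(v)=y+J\in C$ and the bounds hold.
\end{proof}

\begin{prop}\label{prop: holes}
Let $y\in\FF_2^E$ and let $x=(h_{y_e})_{e\in E}$. For every $v\in\Lambda(C)$ there exists $J\in y+C$ such that, for all $e\in E$ and $1\leq p<\infty$,
$$
\|x_e-v_e\|_p^p\geq\begin{cases} 2, & \text{if } e\notin J,\\ 4, & \text{if } e\in J.\end{cases}
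$$
\end{prop}

\begin{proof}
Take $J=y+\lambda(v)$. Then $e\in J$ if and only if $y_e\neq\lambda(v_e)$. The result follows from Proposition~\ref{prop: block lower},
since an odd integer has absolute value at least $1$.
\end{proof}

\begin{theorem}\label{thm: formula}
If $2\leq p<\infty$, then $\cov_p(\Lambda(C))^p=2|E|+2\mu(C)$.
\end{theorem}

\begin{proof}
Given $x$, take $y$ as in Proposition~\ref{prop: rounding}. By Proposition~\ref{prop: joins and cosets}, there is $J\in y+C$ with $|J|\leq\mu(C)$.
Let $v$ be the corresponding lattice point. As $\|x-v\|_\infty\leq 1$ and $p\geq 2$,
$$
\|x-v\|_p^p\leq\|x-v\|_2^2\leq 2|E|+2|J|\leq 2|E|+2\mu(C).
$$
For the opposite inequality, let $y$ be a join of cardinality $\mu(C)$ and take $x$ as in Proposition~\ref{prop: holes}.
Every $J\in y+C$ has at least $\mu(C)$ elements, and hence $\|x-v\|_p^p\geq 2|E|+2\mu(C)$, for all $v\in\Lambda(C)$.
\end{proof}

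\subsection{Covering radius and ear decompositions}
Let $G$ be a graph and let $C_G\subseteq\FF_2^{E_G}$ be its cycle space. Each word of $C_G$ is an edge disjoint union of cycles, and so
$\mu(C_G)$ is the maximum vertex join number, $\mu(G)$. If $G$ is $2$-edge-connected, let $\varphi(G)$ be the least number of ears of even length
in an ear decomposition of $G$, where closed ears are allowed.

\begin{cor}\label{cor: graphs}
Let $G$ be a simple graph without isolated vertices.
\begin{enumerate}
\item[(i)] If $G$ is $2$-edge-connected, then $\cov_2(\Lambda(C_G))^2=2|E_G|+|V_G|+\varphi(G)-1$.
\item[(ii)] If $G$ is bipartite, then $\cov_2(\Lambda(C_G))^2=2|E_G|+2\reg I(X_G)$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite[Theorem~4.5]{Fr93}, $2\mu(G)=|V_G|+\varphi(G)-1$ in case (i). By \cite[Theorem~4.5]{NVV}, $\mu(G)=\reg I(X_G)$ in case (ii).
Now use Theorem~\ref{thm: formula}.
\end{proof}

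\begin{examp}
Let $G$ be a cycle of length $n$. Its joins are the sets of at most $n/2$ edges, and $\Lambda(C_G)=L_0^n\cup L_1^n$.
The squared Euclidean covering radius of this lattice is $3n$, if $n$ is even, and $3n-1$, if $n$ is odd.
\end{examp}

\section{Hardness of approximation}\label{sec: hardness}

\subsection{Joins and quantified formulas}
We start from the following theorem of Haviv, Regev and Ta-Shma. It is the only hardness result that our proofs use.

\begin{theorem}[\cite{HRT07}]\label{thm: source}
There exist constants $B\geq 1$ and $\epsilon>0$ for which the following problem is $\Pi_2$-hard. The input is a $3$-CNF formula, $\Phi$,
whose variables are divided into universal and existential ones, each occurring at most $B$ times. One has to distinguish between two cases.
\begin{enumerate}
\item[(i)] $\Phi$ is \emph{positive}: every assignment of the universal variables extends to an assignment satisfying all clauses.
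\item[(ii)] $\Phi$ is \emph{negative}: there is an assignment of the universal variables all of whose extensions satisfy at most a
fraction $1-\epsilon$ of the clauses.
\end{enumerate}
\end{theorem}

We fix these constants and set
$$
\ts D=2^{B+3},\qquad \delta=\frac{\epsilon}{3B}.
$$
Hardness of approximation for codes was proved in \cite{GMR05}. We need a form of it in which the joins have linear size and are evenly spread, and
we obtain it by adapting the reduction from set cover of that paper.
\smallskip

Let $V$ be the set of variables of $\Phi$, let $n=|V|$ and let $\K$ be the set of clauses. We may assume that no clause is empty and that every
variable occurs, so that $n\leq 3|\K|$. For $u\in V$ and a truth value $t\in\FF_2$, let $\K(u,t)$ be the set of clauses that are satisfied by setting $u=t$.
A \emph{label} of $u$ is a triple $(a,t,T)$ such that
$$
a=(a_1,a_2)\in\FF_2^2,\quad t\in\FF_2,\quad T\subseteq\K(u,t),\quad\text{and}\quad t=a_1 \text{ if $u$ is universal.}
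$$
A variable has at most $D$ labels. Choose pairwise disjoint sets $E_u$, for $u\in V$, each with exactly $D$ elements, and assign labels of $u$ to the
elements of $E_u$ so that each label is used at least once. Let $E=\bigcup_{u}E_u$ and consider the linear map
$$
\partial\colon \FF_2^E\to(\FF_2^2)^V\times\FF_2^{\K}
$$
defined as follows. If $e\in E_u$ has label $(a,t,T)$, then $\partial e$ has $a$ in position $u$, zero in the positions of the other variables and
$T$ as its component in $\FF_2^{\K}$. We define $C_\Phi=\ker\partial$. This code can be computed in polynomial time.

\begin{prop}\label{prop: code gap}
\leavevmode
\begin{enumerate}
\item[(i)] If $\Phi$ is positive, every coset of $C_\Phi$ contains a word $J$ with $|J\cap E_u|=1$, for all $u\in V$.
\item[(ii)] If $\Phi$ is negative, there is a coset of $C_\Phi$ in which every word $J$ satisfies $|J\cap E_u|\geq 1$, for all $u\in V$,
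and $|J\cap E_u|\geq 2$, for at least $\delta n$ variables $u$.
\end{enumerate}
In particular, $\mu(C_\Phi)\leq n$ in the first case and $\mu(C_\Phi)\geq(1+\delta)n$ in the second.
\end{prop}

\begin{proof}
The cosets of $C_\Phi$ are the nonempty fibers of $\partial$. In fact $\partial$ is surjective. Indeed, the labels $(a,a_1,\emptyset)$ give all of $(\FF_2^2)^V$,
and each clause $K$ lies in some $\K(u,t)$, in which case $((t,0),t,\set{K})$ is a label of $u$.
\smallskip

\noindent
(i) Consider the fiber over $((a_u)_{u\in V},T)$. Give each universal variable, $u$, the value $t_u$ equal to the first coordinate of $a_u$, and extend this to an assignment
$(t_u)_{u\in V}$ that satisfies $\Phi$. Then $T$ can be written as a disjoint union of sets $T_u\subseteq\K(u,t_u)$, some of which may be empty.
Let $J$ contain, for each $u$, one element of $E_u$ with label $(a_u,t_u,T_u)$. This word lies in the given fiber.
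\smallskip

\noindent
(ii) Let $\tau$ be an assignment of the universal variables as in Theorem~\ref{thm: source}(ii). Set $a_u=(\tau_u,1)$, if $u$ is universal, and $a_u=(0,1)$, otherwise.
Let $J$ be any word with $\partial J=((a_u)_{u\in V},\K)$. As $a_u\neq 0$, the set $J\cap E_u$ is nonempty, for every $u$.
Let $W$ be the set of variables for which it has at least two elements.

If $u\notin W$, the only element of $J\cap E_u$ has a label of the form $(a_u,t_u,T_u)$, and $t_u=\tau_u$ if $u$ is universal. Thus we can choose values $t_u$,
for $u\in W$, so that $(t_u)_{u\in V}$ extends $\tau$. Each clause appears in the label of some element of $J$. If this element belongs to $E_u$, with $u\notin W$,
the clause is satisfied by our assignment. Therefore each of the unsatisfied clauses, of which there are at least $\epsilon|\K|$, contains a variable of $W$.
We conclude that $B|W|\geq\epsilon|\K|\geq\epsilon n/3$, i.e., that $|W|\geq\delta n$.
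\smallskip

\noindent
The last assertion follows from Proposition~\ref{prop: joins and cosets}.
\end{proof}

\subsection{The Euclidean norm}

\begin{theorem}\label{thm: euclidean}
Let $p\geq 2$ be rational and let $1\leq\gamma<(1+\frac{\delta}{D+1})^{1/p}$. Then $\CRP_\gamma$ is $\Pi_2$-hard in the $\ell_p$ norm,
even for lattices $\Lambda$ with $2\ZZ^N\subseteq\Lambda\subseteq\ZZ^N$.
\end{theorem}

\begin{proof}
Given $\Phi$, compute a basis of $\Lambda=\Lambda(C_\Phi)$. Since $|E|=Dn$, Theorem~\ref{thm: formula} and Proposition~\ref{prop: code gap} yield
$$
\cov_p(\Lambda)^p\leq 2(D+1)n \quad\text{or}\quad \cov_p(\Lambda)^p\geq 2(D+1+\delta)n,
$$
according to whether $\Phi$ is positive or negative. By the choice of $\gamma$, we can compute, in polynomial time, a rational number $r$ with
$r^p\geq 2(D+1)n$ and $(\gamma r)^p<2(D+1+\delta)n$. Then $\Phi\mapsto(\Lambda,r)$ is a reduction from the problem of Theorem~\ref{thm: source}.
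\end{proof}

\begin{cor}\label{cor: complete}
The Euclidean covering radius problem, $\CRP_1$, is $\Pi_2$-complete. Moreover, there exists $\gamma>1$ such that the Euclidean covering radius cannot be
approximated within $\gamma$ in polynomial time, even with an oracle for $\mathsf{NP}$, unless the polynomial hierarchy collapses.
\end{cor}

\begin{proof}
The problem belongs to $\Pi_2$ by \cite{GMR05}, and it is $\Pi_2$-hard by Theorem~\ref{thm: euclidean}. By the same theorem, an algorithm as in the
statement would give $\Pi_2\subseteq\mathsf{P}^{\mathsf{NP}}$.
\end{proof}

\subsection{Symmetric norms}
A norm on $\RR^N$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. Its dual norm, $\|\cdot\|_*$, is then
symmetric too. By convexity, a symmetric norm is nondecreasing in the absolute value of each coordinate, and it does not increase when a vector is replaced by an
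average of its rearrangements. Averaging over all rearrangements shows that the maximum of $\langle\one,x\rangle/\|x\|$ is attained at $x=\one$, so that
\begin{equation}\label{eq: ones}
\|\one\|\,\|\one\|_*=N.
\end{equation}

\begin{definition}\label{def: computable}
A family of symmetric norms, one on each $\RR^N$, is \emph{efficiently computable} if, for every fixed $\eta>0$, the dual norm of a rational vector can be
computed within a factor $1+\eta$ in polynomial time.
\end{definition}

\noindent
The $\ell_p$ norms, with $p\geq 1$ rational or $p=\infty$, are examples. Another is the sum of the $\lceil\sqrt N\rceil$ largest absolute values of the coordinates.
\smallskip

To treat all these norms at once, we first strengthen the gap. Group the coordinates of $\Lambda(C_\Phi)$ according to the sets $E_u$. With $k=8D$, the lattice then lies in $(\RR^k)^V$,
whose elements we write as $x=(x_u)_{u\in V}$. Set
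$$
\ts \alpha=\sqrt{2D+2},\qquad \beta=\sqrt{2D+4},\qquad \gamma_0=1+\delta\,\frac{\beta-\alpha}{\alpha}>1.
$$

\begin{prop}\label{prop: max versus mean}
\leavevmode
\begin{enumerate}
\item[(i)] If $\Phi$ is positive, then for every $x\in(\RR^k)^V$ there exists $v\in\Lambda(C_\Phi)$ such that $\max_u\|x_u-v_u\|_2\leq\alpha$.
\item[(ii)] If $\Phi$ is negative, then there exists $x\in(\RR^k)^V$ such that, for all $v\in\Lambda(C_\Phi)$, we have $\frac1n\sum_u\|x_u-v_u\|_2\geq\gamma_0\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Apply Proposition~\ref{prop: rounding} with the word $J$ of Proposition~\ref{prop: code gap}(i). Then $\|x_u-v_u\|_2^2\leq 2(D-1)+4=\alpha^2$, for all $u$.
\smallskip

\noindent
(ii) Apply Proposition~\ref{prop: holes} to a word $y$ in the coset of Proposition~\ref{prop: code gap}(ii). For each $v$ we obtain a word $J$ of this coset with
$\|x_u-v_u\|_2^2\geq 2D+2|J\cap E_u|$, for all $u$. Hence all $n$ distances are at least $\alpha$, and at least $\delta n$ of them are at least $\beta$.
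\end{proof}

Passing from the Euclidean norm to other norms by means of embeddings is a technique of Regev and Rosen \cite{RR06}. We use it in dual form, with quotients in place of
subspaces, which keeps the lattices of full rank. As $k$ is a constant, no randomness is needed. We denote by $\bar w$ the average of the coordinates of a vector $w$.

\begin{prop}\label{prop: frame}
Let $0<\theta<1$. There exist $m$, a rational $m\times k$ matrix, $M$, of rank $k$, and a rational vector $w\in[0,2]^m$, with $\bar w>0$, having the following property.
For every unit vector $y\in\RR^k$ there is a permutation, $\sigma$, such that
\begin{equation}\label{eq: frame}
\big|\,|(My)_j|-w_{\sigma(j)}\big|\leq\theta\bar w,\quad\text{for } j=1,\dots,m.
\end{equation}
\end{prop}

\begin{proof}
Let $c\in(0,1]$ be the mean of $|z_1|$ over the unit sphere of $\RR^k$ and let $\eta=\theta c/2$. For large $m$, the sphere can be partitioned into
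measurable sets $\Omega_1,\dots,\Omega_m$, of equal measure and of diameter at most $\eta/4$; see \cite{Le06}. Choose $g_j\in\QQ^k$ at distance at most $\eta/2$ from
all points of $\Omega_j$. Let $M$ have rows $g_1,\dots,g_m$ and let $w_j$ be the absolute value of the first coordinate of $g_j$. Then $w_j\leq 2$ and
$\bar w\geq c-\eta/2\geq c/2$, so that $\eta\leq\theta\bar w$.

Given $y$, let $O$ be an orthogonal map sending $y$ to the first unit vector. By comparing measures, the union of any $i$ of the sets $O(\Omega_j)$ meets at least $i$ of the sets
$\Omega_1,\dots,\Omega_m$. By Hall's marriage theorem, there is a permutation $\sigma$ with $O(\Omega_j)\cap\Omega_{\sigma(j)}\neq\emptyset$, for all $j$. It follows that
$\|Og_j-g_{\sigma(j)}\|_2\leq\eta$. Since $(My)_j$ is the first coordinate of $Og_j$, we get \eqref{eq: frame}. Finally, \eqref{eq: frame} and $\theta<1$ imply that $My\neq 0$,
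and so $M$ has rank $k$.
\end{proof}

Let $\pi\colon(\RR^m)^V\to(\RR^k)^V$ be given by $\pi(\xi)_u=M^{\mathsf T}\xi_u$. For a symmetric norm on $(\RR^m)^V=\RR^{mn}$, define
$$
\kappa=\frac{n}{\|(w,\dots,w)\|_*}.
$$

\begin{prop}\label{prop: quotient}
\leavevmode
\begin{enumerate}
\item[(i)] For every $\xi\in(\RR^m)^V$, we have $\|\xi\|\geq\frac{\kappa}{1+\theta}\cdot\frac1n\sum_u\|\pi(\xi)_u\|_2$.
\item[(ii)] For every $z\in(\RR^k)^V$, there exists $\xi\in\pi^{-1}(z)$ with $\|\xi\|\leq\frac{\kappa}{1-\theta}\max_u\|z_u\|_2$.
\item[(iii)] $\|\one\|\leq 2m\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
For $t\in\RR_{\geq0}^V$, let $\nu(t)=\|(t_uw)_{u\in V}\|_*$. Averaging over the permutations of $V$, we obtain
\begin{equation}\label{eq: average}
\ts \nu(t)\geq\bar t\,\nu(\one)=\frac1\kappa\sum_u t_u.
\end{equation}
Let $y\in(\RR^k)^V$, write $My=(My_u)_{u\in V}$ and set $t_u=\|y_u\|_2$. By \eqref{eq: frame}, the vector of absolute values of the coordinates of $My$ differs from a rearrangement of
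$(t_uw)_u$ by a vector that is bounded, coordinatewise, by $\theta\,(t_u\bar w\one)_u$. Now $(t_u\bar w\one)_u$ is an average of rearrangements of $(t_uw)_u$, and therefore its dual norm is at most $\nu(t)$.
By the triangle inequality,
\begin{equation}\label{eq: sandwich}
(1-\theta)\,\nu(t)\leq\|My\|_*\leq(1+\theta)\,\nu(t).
\end{equation}

\noindent
(i) Choose unit vectors $y_u$ with $\langle y_u,\pi(\xi)_u\rangle=\|\pi(\xi)_u\|_2$. Then $t=\one$ and, by \eqref{eq: sandwich},
$$
\ts \sum_u\|\pi(\xi)_u\|_2=\langle My,\xi\rangle\leq(1+\theta)\frac n\kappa\,\|\xi\|.
$$

\noindent
(ii) Let $R=\max_u\|z_u\|_2$. As $M$ is injective, $My\mapsto\langle y,z\rangle$ is a well defined linear form on a subspace of $(\RR^m)^V$. By \eqref{eq: average} and \eqref{eq: sandwich},
$$
\ts |\langle y,z\rangle|\leq R\sum_u t_u\leq R\kappa\,\nu(t)\leq\frac{R\kappa}{1-\theta}\,\|My\|_*.
$$
By the Hahn--Banach theorem, there exists $\xi$, with $\|\xi\|\leq R\kappa/(1-\theta)$, such that $\langle My,\xi\rangle=\langle y,z\rangle$, for all $y$. The last condition says that $\pi(\xi)=z$.
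\smallskip

\noindent
(iii) Since $w\in[0,2]^m$, we get from \eqref{eq: ones} that $n/\kappa\leq2\|\one\|_*=2mn/\|\one\|$.
\end{proof}

\begin{theorem}\label{thm: symmetric}
Let $1\leq\gamma<\gamma_0$. Then $\CRP_\gamma$ is $\Pi_2$-hard in every efficiently computable family of symmetric norms. Furthermore, the lattices produced by the reduction do not depend on the family.
\end{theorem}

\begin{proof}
Fix $0<\theta<1$ such that
\begin{equation}\label{eq: theta}
\gamma_0\,\frac{1-\theta}{(1+\theta)^3}>\gamma,
\end{equation}
and take $m$, $M$ and $w$ as in Proposition~\ref{prop: frame}. Let $S=M(M^{\mathsf T}M)^{-1}$, which is a rational right inverse of $M^{\mathsf T}$.
Let $Z$ be a lattice of rational vectors spanning $\ker M^{\mathsf T}$, scaled so that every point of $\ker M^{\mathsf T}$ is at $\ell_\infty$ distance at most $\theta/(2m)$ from $Z$.
These data depend neither on $\Phi$ nor on the norm. Given $\Phi$, define
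$$
\Lambda'=\set{(Sv_u+\omega_u)_{u\in V} : v\in\Lambda(C_\Phi),\ \omega\in Z^V}\subseteq(\RR^m)^V.
$$
As $\RR^m=S(\RR^k)\oplus\ker M^{\mathsf T}$, this is a full rank lattice, and $\pi(\Lambda')=\Lambda(C_\Phi)$. A basis of it is obtained in polynomial time from bases of $\Lambda(C_\Phi)$ and $Z$.
Using Definition~\ref{def: computable}, we also compute a rational number $r$ with
\begin{equation}\label{eq: r}
\kappa\alpha\,\frac{1+\theta}{1-\theta}\leq r\leq\kappa\alpha\,\frac{(1+\theta)^2}{1-\theta}.
\end{equation}

Suppose that $\Phi$ is positive and let $\xi\in(\RR^m)^V$. By Proposition~\ref{prop: max versus mean}(i) and Proposition~\ref{prop: quotient}(ii), there exist $v\in\Lambda(C_\Phi)$ and $\xi'$ such that
$$
\ts \pi(\xi')=\pi(\xi)-v\quad\text{and}\quad\|\xi'\|\leq\frac{\kappa\alpha}{1-\theta}.
$$
Each $\xi_u-Sv_u-\xi'_u$ lies in $\ker M^{\mathsf T}$, and so it is at $\ell_\infty$ distance at most $\theta/(2m)$ from some $\omega_u\in Z$. By Proposition~\ref{prop: quotient}(iii), and since $\alpha\geq1$,
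the distance from $\xi$ to $(Sv_u+\omega_u)_u\in\Lambda'$ is at most
$$
\|\xi'\|+\frac{\theta}{2m}\|\one\|\leq\frac{\kappa\alpha}{1-\theta}+\theta\kappa\leq\kappa\alpha\,\frac{1+\theta}{1-\theta}\leq r.
$$
Hence $\cov(\Lambda')\leq r$.
\smallskip

Suppose now that $\Phi$ is negative. Take $x$ as in Proposition~\ref{prop: max versus mean}(ii) and let $\xi=(Sx_u)_u$. If $v'\in\Lambda'$, then $\pi(\xi-v')=x-v$, for some $v\in\Lambda(C_\Phi)$.
By Proposition~\ref{prop: quotient}(i), \eqref{eq: r} and \eqref{eq: theta},
$$
\|\xi-v'\|\geq\frac{\kappa\gamma_0\alpha}{1+\theta}\geq\gamma_0\,\frac{1-\theta}{(1+\theta)^3}\,r>\gamma r.
$$
Hence $\cov(\Lambda')>\gamma r$. We conclude that $\Phi\mapsto(\Lambda',r)$ is a reduction from the problem of Theorem~\ref{thm: source}.
\end{proof}

\begin{rmk}
Our constants are absolute, but they depend on those of Theorem~\ref{thm: source} and are close to $1$. In the Euclidean norm, nothing beyond a constant factor can be expected.
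Since $\CRP_2$ is in $\mathsf{AM}$ \cite{GMR05}, it is not $\Pi_2$-hard unless the polynomial hierarchy collapses. Moreover, Dadush \cite{Da19} showed that the slicing conjecture,
since proved by Klartag and Lehec \cite{KL25}, places $\CRP_\gamma$ in $\mathsf{coNP}$ for some constant $\gamma$. We do not know the supremum of the factors for which the problem is $\Pi_2$-hard.
\end{rmk}

\end{document}
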